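\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\Kvar}{\mathrm{K}^{\mathrm{var}}}
\newcommand{\wtG}{\widetilde{G}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
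\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GO}{GO}

\title{Spin lifts of motivic Galois representations\\ and a multiplicativity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If an orthogonal Galois representation comes from algebraic geometry, then by
the conjecture of Fontaine and Mazur so should its geometric lifts to the spin
group. We study the obstruction to realizing such a lift by a motive. The main
theorem says that this obstruction is multiplicative, in the way Euler
characteristics are, for every morphism of varieties and for cohomology with
arbitrary self-dual motivic coefficients.

We deduce the conjecture for the spin lifts of the middle cohomology of
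$\cV\otimes\cH$ on a smooth projective variety. Here $\cV$ is any pure
self-dual motivic local system, and $\cH$ is any self-dual isotypic part of even
rank in the middle cohomology of a smooth projective family with a finite group
action. If $\cV$ is trivial, the condition on the rank is not needed. The
proof uses the Langlands correspondence for function fields. One of its steps
yields the conjecture for Noot's representations of lifted abelian
$D_k^{\mathbf H}$-type.
\medskip\par\noindent
\emph{2020 Mathematics Subject Classification} 11F80, 14C15, 14D24, 11G10
\end{abstract}

\section*{Introduction}
A $p$-adic representation of the absolute Galois group of a number field is
\emph{geometric} if it ramifies at finitely many places only and is potentially
semi-stable above $p$. Fontaine and Mazur \cite[conjecture~1]{FM} expect every
irreducible geometric representation to \emph{come from algebraic geometry},
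that is, to be a subquotient of a Tate twist of the cohomology of a smooth
projective variety.

Lifting produces geometric representations for which no variety is in sight.
One starts from a representation which comes from geometry and takes values in
a connected reductive group $G$. Following Noot \cite{Noot}, a \emph{weak
geometric lift} is a geometric representation with values in a group $\wtG$
whose derived group covers that of $G$, and which has the same projection to the
adjoint group. Such lifts were constructed by Wintenberger \cite{Win} and
Patrikis \cite{Pat}. For abelian varieties, Noot showed that the only lifts not
accounted for by abelian varieties are the spin lifts in type
$D_k^{\mathbf H}$, and he left the conjecture open for these.

Orthogonal representations are everywhere, because of Poincar\'e duality, so the
spin lifts are the principal case of the problem. To find a motive for them is to
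generalize the construction of Kuga and Satake. Patrikis conjectures that this
is always possible, and Serre \cite[\S8]{Serre:mot} had asked the underlying
question, whether the derived group of the connected motivic Galois group is simply
connected. The examples outside abelian motives that we know of in the literature
arise from rigid local systems, see \cite{Pat:rigid}.

In section~\ref{prelim} we attach to each motive $M$ over $\bar\QQ$ an element
$w(M)$ of a group killed by $2$. If $M$ is orthogonal, $w(M)$ is the
obstruction to a motivic spin lift. For a motivic sheaf $K$ on a variety $X$,
let $w(X,K)$ be the sum of the $w(\rH^i_c(X,K))$. Our main result,
theorem~\ref{main}, is the formula
\[
w(Y,h^*K\otimes\tau)=\rk(\tau)\cdot w(X,\chi_h\cdot K).
\]
It holds for every morphism $h\colon Y\to X$, every self-dual $K$ on $X$ and every
self-dual local system $\tau$ with finite monodromy on $Y$. The function
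$\chi_h$ is the Euler characteristic of the fibres of $h$. No smoothness or
properness is assumed. Nor is anything assumed about the origin of $K$, which may
be cut out of a family by any motivic projector, with any field of coefficients.

Whenever the right hand side vanishes, one obtains a case of the conjecture of
Fontaine and Mazur. Let $X$ be smooth and projective of dimension $d$ and let $\cV$
be a pure self-dual motivic local system on $X$. Let $\cH$ be a self-dual
isotypic part of the middle cohomology of a smooth projective $X$-scheme on
which a finite group acts. Theorem~\ref{FM-main} proves the conjecture for the
spin lifts of $\rH^d(X,\cV\otimes\cH)$, when this space is orthogonal, provided
that
\begin{itemize}
\item the rank of $\cH$ is even, or
\item the local system $\cV$ is trivial.
\end{itemize}
In the first case, $\cH$ can be the $\rH^1$ of any family of curves, or any
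self-dual local system of even rank with finite monodromy. The second case
contains the middle cohomology of every smooth projective variety of even
dimension, as well as its orthogonal isotypic parts under finite groups.

Sections~\ref{lifting} and~\ref{families} provide the basic tool, which is that
the obstruction does not change in a family, even at a degenerate fibre. This rests
on the fact that a local system of geometric origin remains so when it is lifted
to the universal cover of its monodromy group. Deforming to a CM point, as in
Deligne's work \cite{Del:cycles} on Hodge cycles, then disposes of abelian
varieties and answers Noot's question. In section~\ref{twists} we show that
$w(U,-)$ is a derivation on the self-dual motivic local systems over an open
subset $U$ of $\PP^1$, and we deduce the formula for finite morphisms.
Section~\ref{multiplicativity} treats arbitrary morphisms, and
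section~\ref{galois} contains the applications to Galois representations.

Several ideas are borrowed. Realizing a local system as a Hecke eigenvalue on
an object of geometric origin is the method of Yun \cite{Yun}, Patrikis
\cite{Pat:rigid} and F{\ae}rgeman \cite{Fae} for rigid local systems. Our local
systems are not rigid. We isolate them by poles of $L$-functions, as
proposed by Langlands \cite{Lan}, using test functions of the kind geometrized by
Frenkel and Ng\^o \cite{FN}. The argument with divisors in
section~\ref{multiplicativity} is adapted from the degree formula and the
double point relation in algebraic cobordism, \cite{LM} and \cite{LP}.

Serre's question is not answered in general. For instance, we do not
obtain the spin lift of $\rH^2$ of an arbitrary threefold. Our motives are
those of Nori and Andr\'e, which suffices for the conjecture of Fontaine and
Mazur. We do not claim that they are cut out by algebraic cycles.

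\section{Preliminaries}\label{prelim}
\subsection{Conventions.}
A \emph{variety} is a reduced quasi-projective scheme over $\bar\QQ\subset\CC$, and
its points are its $\bar\QQ$-points. Sheaves, motives and representations have
coefficients in $\Lambda=\CC$, which we identify with $\bar\QQ_\ell$ or
$\bar\QQ_p$ when needed. Normal crossings are always strict.

\subsection{Motivic sheaves.}
Let $D(X)$ be the derived category of Nori motivic sheaves on a variety $X$,
constructed in \cite{IM}, \cite{Ter} and \cite{Tub}. These categories have
weights, the six operations and Verdier duality. The Betti realization is
conservative and commutes with the operations. On a point one obtains Nori's
motives. The pure ones are the motives of Andr\'e \cite{And}, see \cite{Ara},
so they are direct factors of sums of motives $\rH^i(Z)(j)$ with $Z$ smooth and
projective. We write $\cG$ for the Tannaka group of Nori motives over $\bar\QQ$.

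Given a morphism $Y\to C$ to a smooth curve and a point $s\in C$ with a local
parameter, we use the nearby cycles functor $\psi_s\colon D(Y-Y_s)\to D(Y_s)$.
See \cite[\S5]{IM}, and \cite{Ayo}, whose construction applies to $D$ by
\cite{Tub}. It realizes to the usual functor and commutes with proper direct
images. It has the usual natural maps for inverse images, tensor
products and extraction of a root of the parameter. By conservativity, these
are isomorphisms whenever they are so topologically. If $i$ and $j$ are the
inclusions of $Y_s$ and of its complement, the unipotent part of $\psi_s$ fits
in a triangle
\begin{equation}\label{triangle}
i^*j_*K\longrightarrow\psi^u_sK\longrightarrow\psi^u_sK(-1).
\end{equation}

\subsection{Motivic local systems.}\label{mls}
Let $X$ be smooth and connected. The objects of $D(X)$ whose realization is
a local system form a tannakian category, that of \emph{motivic local systems}.
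It contains the local systems with finite monodromy. A local system is \emph{of
geometric origin} if each irreducible constituent is, on a dense open
subset, a direct factor of some $R^ig_*\Lambda$ with $g$ smooth and projective.
This holds for the realization of any motivic local system, in particular for
any sheaf $R^if_!\Lambda$ on an open set where it is lisse. The local monodromy of such
a system is quasi-unipotent.

Let $H$ be the Tannaka group of a motivic local system and let
$H_{\mathrm{mon}}\subset H$ be the Zariski closure of its monodromy. Then
$H_{\mathrm{mon}}$ is normal in $H$, and the representations of
$H/H_{\mathrm{mon}}$ are the constant objects, see \cite{Jac} and
\cite[\S2.3]{JT}. The fibre at a point $x$ gives a homomorphism
$s_x\colon\cG\to H$, well defined up to conjugation by $H_{\mathrm{mon}}$.
If $X$ is a curve, $\psi_x$ defines $s_x$ for every point of its smooth
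completion. The composite $\cG\to H/H_{\mathrm{mon}}$ is surjective and does
not depend on $x$.

\subsection{The obstruction.}\label{obstruction}
For a linear algebraic group $H$ over $\CC$, let $\pi(H)$ be the torsion subgroup
of $\pi_1(H(\CC))$. It is the fundamental group of the derived group of a
Levi subgroup of $H^0$. Put $\Pi=\varprojlim\pi(H)$, where $H$ runs over the
algebraic quotients of $\cG$, and let $\cD$ be the derived group of a Levi
subgroup of $\cG^0$. A homomorphism from $\cD$ to a connected semi-simple group $G$
lifts to the universal cover of $G$ if and only if the induced map $\Pi\to\pi(G)$ is zero.

For an orthogonal representation $V$ of $\cD$, let $w(V)\in\Hom(\Pi,\ZZ/2\ZZ)$ be the
obstruction to lifting $\cD\to\SO(V)$ to the spin group. It is additive in $V$.
It vanishes on $W\oplus W^\vee$ and on a tensor product of two symplectic
representations, because special linear and symplectic groups are simply
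connected. We extend $w$ additively to all virtual representations by giving it
the value $0$ on the irreducible ones which are not orthogonal. This is
consistent, since in an orthogonal representation these constituents add up to
some $W\oplus W^\vee$. For the analogous reason, $w$ vanishes on symplectic
representations. Restriction to $\cD$ defines $w$ on motives. Note that $\cD$ acts
trivially on motives of rank one.

We have $w(A^\vee)=w(A)$. If $A$ and $B$ are self-dual virtual representations, then
\begin{equation}\label{leibniz}
w(A\otimes B)=\dim(B)\,w(A)+\dim(A)\,w(B).
\end{equation}
Indeed, each of them can be assumed to be orthogonal or symplectic. If one is
symplectic, both sides vanish. If both are orthogonal, the formula describes the effect of
$\SO(A)\times\SO(B)\to\SO(A\otimes B)$ on fundamental groups.

\subsection{Grothendieck groups.}
Let $\rK(X)$ be the Grothendieck ring of $D(X)$, modulo the relations
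$[K(1)]=[K]$. We call its elements \emph{classes}. A class is \emph{lisse} if it is a combination of
motivic local systems, and \emph{self-dual} if it is fixed by Verdier duality.
For $K\in\rK(X)$ and a subvariety $Z\subset X$ we put
\[
w(Z,K)=w\bigl(R\Gamma_c(Z,K)\bigr).
\]
This is additive in $K$ and additive over stratifications of $Z$.

The rank $\rk(K)$ is a constructible function on $X$. A morphism $h\colon Y\to X$
has a class $[Y]=[h_!\Lambda]$, whose rank is the function $\chi_h$. We denote by
$\Kvar(X)$ the subgroup generated by these classes. It is stable under $f^*$ and
$f_!$. Constructible functions are regarded as elements of $\Kvar(X)$, the
characteristic function of a subvariety being identified with its class.

The next lemma is the motivic version of a theorem of Laumon \cite{Lau}.

\begin{lemma}\label{duality}
If $j$ is an open immersion and $i$ is the complementary closed immersion,
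then $[i^*j_*K]=0$ for all $K$. On the groups $\rK$, duality commutes with
$f_!$, $f^*$ and $\otimes$. In particular, these operations preserve self-dual
classes, all elements of $\Kvar(X)$ are self-dual, and dual classes have the
same invariant $w(X,-)$.
\end{lemma}
\begin{proof}
By blowing up and proper base change, the closed subset can be assumed to be a
Cartier divisor. The vanishing of a class can be checked on a stratification, so
we can assume that the divisor is principal and apply (\ref{triangle}). It
follows that $f_!=f_*$ on $\rK$ for every $f$, so duality commutes with $f_!$.
Every class is a sum of lisse classes on smooth strata, extended by zero, and
duality now acts on such a sum by dualizing the local systems. Hence it commutes
with $f^*$ and $\otimes$.
\end{proof}

A pair $(Y,D)$ over a curve is \emph{semi-stable at $s$} if $Y$ is smooth and
$Y_s+D$ is a reduced divisor with normal crossings. We then write $Y_s^\circ$
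for the set of points of $Y_s$ where $Y_s+D$ is smooth. We allow the curve to be shrunk around $s$.

\begin{lemma}\label{nearby}
\textup{(i)} Let $(Y,D)$ be semi-stable at $s$ and let $\cV$ be a motivic local
system on $Y-Y_s-D$, extended by zero along $D$. On $Y_s^\circ$, the sheaf
$\psi_s\cV$ is a local system of the same rank, whose formation commutes with
tensor products. Its class vanishes on $Y_s-Y_s^\circ$.

\textup{(ii)} For any variety over a curve, $\psi_s$ preserves classes of rank
zero, and it takes a class $[Z]$ to a combination of classes of varieties of
dimension less than $\dim Z$.
\end{lemma}
\begin{proof}
The assertions on $Y_s^\circ$, and the vanishing of $\psi_s\cV$ along $D$, can be read off
from the Betti realization. Let $E$ be a component of $Y_s-D$ and let $j$ be the inclusion
of $E\cap Y_s^\circ$ in $E$. The adjunction map
$(\psi_s\cV)_{|E}\to j_*j^*(\psi_s\cV)_{|E}$ is an isomorphism. Indeed, at a point where the
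parameter is $z_1\cdots z_c$, both stalks are the cohomology of $\cV$ on the
torus $z_1\cdots z_c=\epsilon$. Lemma~\ref{duality} now gives (i).

For (ii), stratify so that the class in question is lisse, and apply semi-stable
reduction \cite[theorem~7.17]{KM} to relative compactifications of the strata which
dominate the curve. By noetherian induction and compatibility with proper
direct images, this reduces us to (i).
\end{proof}

\section{Lifting local systems of geometric origin}\label{lifting}
Let $C$ be a smooth connected curve, let $g\colon Y\to C$ be smooth and projective
and put $\cV=\bigoplus R^ig_*\Lambda$. The neutral component $G$ of the Zariski
closure of the monodromy of $\cV$ is semi-simple, \cite[4.2.9]{Del:hodge}. Let
$\wtG$ be its universal cover.

\begin{thm}\label{geometric-lift}
After replacing $C$ by a connected finite \'etale cover, the monodromy of $\cV$
lifts to a homomorphism $\sigma\colon\pi_1(C)\to\wtG$ such that $r\circ\sigma$ is
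of geometric origin for every representation $r$ of $\wtG$.
\end{thm}

The proof takes up this section, in which all sheaves are $\ell$-adic.

\subsection{Reductions.}\label{reductions}
Spread $g$ out over a ring $R$ obtained from the integers of a number field by
inverting finitely many primes, including $\ell$. We keep the notation $C$ for
the model and enlarge $R$ freely. After a finite \'etale cover, the arithmetic
and geometric monodromy groups are connected. The former normalizes $G$, so it
maps to $G^\ad$. As $\wtG\to G^\ad$ is a local isomorphism of $\ell$-adic groups,
a further cover yields a continuous lift $\sigma$ to $\wtG$ on the arithmetic
fundamental group. On the geometric fundamental group its projection to $G$
differs from the monodromy by a finite central character, which one more
cover removes. The geometric image of $\sigma$ is Zariski dense.

Representations of $G^\ad$ give local systems of geometric origin, since
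the irreducible ones occur in tensor powers of $\cV$. An irreducible representation $r$
of $\wtG$ has the same central character as some minuscule or trivial
representation $r_0$, and it occurs in $r_0\otimes(r_0^\vee\otimes r)$. It
therefore suffices to treat $L=r_0\circ\sigma$, of rank $n>1$. Its determinant is trivial.
The weights of $r_0$ have multiplicity one, so $r_0\otimes r_0^\vee$ is
multiplicity free. Thus
\[
\End(L)=\Lambda\oplus M_1\oplus\dots\oplus M_b,
\]
where the $M_i$ come from distinct non-trivial irreducible representations of $G^\ad$.

Shrinking $C$, we can write $C=\bar C-S$, where $\bar C$ is smooth and
projective over $R$, of genus $\gamma$, and $S$ is a non-empty disjoint union of
sections. We can assume that $S$ supports the divisor of a rational differential
$\omega$ on every fibre, that $C$ has a section $y$ and that $n$ is invertible in
$R$. On the complement in $\bar C$ of a divisor which is finite \'etale over $R$, any
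lisse sheaf is tame, and it has the same geometric monodromy on all fibres,
\cite[XIII]{SGA1}.

Let $R\to\FF$ be a map to a finite field with $q$ elements. Write $E$ for the
function field of $C_\FF$ and $\bA$ for its ring of ad\`eles. We use the Langlands
correspondence for general linear groups over $E$, its compatibility with the local
correspondence, and the purity of irreducible sheaves with determinant of finite order
\cite[VI.9, VII.5, VII.6]{Laf}. It attaches to $L$ a cuspidal representation
$\pi_L$ of $\PGL_n(\bA)$. Let $J_N\subset\PGL_n(\bA)$ be the principal congruence
subgroup of level $NS$.

\begin{lemma}\label{level}
There is an integer $N$, independent of $R\to\FF$, such that $\pi_L$ contains a
$J_N$-invariant form which does not vanish at $1$.
\end{lemma}
\begin{proof}
As $L$ is tame, the new vector $\phi$ of $\pi_L$ is invariant under $J_n$. Form its
Whittaker function using $\omega$. By \cite{JPSS}, this function is non-zero at a
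diagonal matrix $g_0$ which is trivial outside $S$ and whose valuations depend
only on $n$ and on the divisor of $\omega$. So $\phi(ug_0)\neq0$ for some upper
unipotent $u$. By Riemann--Roch, we can multiply $u$ on the left by a rational
matrix so that its $(i,j)$ entry has poles bounded by $2\gamma(j-i)S$. The
translate of $\phi$ by $ug_0$ then has bounded level.
\end{proof}

\subsection{The test functions.}
Fix such an $N$, give $J_N$ volume $1$, and fix an integer
\[
d>n^4\bigl(2\gamma+(N+1)|S|\bigr).
\]
Let $z$ be a closed point of $C_\FF$, of degree $\delta$, and put $q_z=q^\delta$. Let
$f_z$ be the power series in variables $u,u',t_1,\dots,t_b$, with coefficients in the
spherical Hecke algebra at $z$, whose Satake transform takes $a\in\SL_n(\CC)$ to
\[
\bigl(1+u^\delta q_z^{(n-1)/2}\tr a\bigr)
\bigl(1+u'^{\,\delta}q_z^{(n-1)/2}\tr a^{-1}\bigr)
\prod_{i=1}^b\det\bigl(1-t_i^\delta\,\mathrm{Ad}(a)\otimes\Fr_z\bigm|
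\End(\CC^n)\otimes M_i\bigr)^{-1}.
\]
Take the product of the $f_z$, with the characteristic function of $J_N$ at the
places in $S$. The coefficient of $uu't_1^d\cdots t_b^d$ is a sum over pairs of
rational points, namely those contributing $u$ and $u'$. For $x\in C(\FF)$, let $f^x$ be
the term of the pair $(x,y)$.

Suppose that an automorphic representation has the same Satake parameters on $C$ as a
semi-simple Weil sheaf $\tau$ of rank $n$. Then $f^x$ acts on its $J_N$-invariants by the scalar
\begin{equation}\label{eigenvalue}
\lambda_x(\tau)=q^{n-1}\tr(\Fr_x\mid\tau)\tr(\Fr_y\mid\tau^\vee)\prod_{i=1}^bc_i(\tau),
\end{equation}
where $c_i(\tau)$ is the coefficient of $t^d$ in the $L$-function of
$\End(\tau)\otimes M_i$ on $C_\FF$. Put
\[
\Theta(x)=\sum_{g\in\PGL_n(E)}f^x(g).
\]

\begin{lemma}\label{spectral}
One has $\Theta(x)=\sum_\tau m_\tau\lambda_x(\tau)$, a finite sum over
geometrically irreducible sheaves $\tau$, with constants $m_\tau\geq0$ and
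$m_L>0$. When $\FF$ runs over the finite extensions of a given residue field of $R$, these sheaves
fall into finitely many geometric isomorphism classes.
\end{lemma}
\begin{proof}
Consider a cuspidal representation of a Levi subgroup whose induction has
$J_N$-invariants, and let $\tau$ be the corresponding Weil sheaf of rank $n$. The local
correspondence preserves depth \cite{ABPS}, so the slopes of $\tau$ along $S$ are
at most $N$. Suppose that $M_i^\vee$ does not occur geometrically in
$\End(\tau)$. Then $\End(\tau)\otimes M_i$ has compactly supported cohomology in
degree one only. By the formula of Grothendieck, Ogg and Shafarevich, its $L$-function is a
polynomial of degree less than $d$, and $c_i(\tau)=0$.

So if $\lambda_x(\tau)\neq0$, all the $M_i^\vee$ occur. Counting dimensions, we
find that $\End(\tau)\cong\End(L)$ geometrically, and in particular that $\tau$ is
geometrically irreducible. Hence $f^x$ kills all representations induced from
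cuspidal data on proper Levi subgroups, and so it kills the pseudo-Eisenstein series
attached to these data. These series are dense in the orthogonal
complement of the cusp forms, \cite[II.1.12, II.2.4]{MW}. Evaluating the kernel of
$f^x$ at $(1,1)$ gives the formula, with $m_\tau=\sum|\phi(1)|^2$, the sum being over an
orthonormal basis of the $J_N$-invariant cusp forms attached to $\tau$. Lemma~\ref{level} gives
$m_L>0$.

Finally, $\PGL_n$ acts faithfully on $\End(\CC^n)$. The isomorphism
$\End(\tau)\cong\End(L)$ thus shows that the projective geometric monodromy of $\tau$
is the composite of $\sigma$ with a homomorphism $\wtG\to\PGL_n$. Therefore $\tau$ is
geometrically of the form $(r\circ\sigma)\otimes\kappa$, with $\dim r=n$ and
$\kappa^n=1$. There are finitely many such $r$, and finitely many such $\kappa$
because $n$ is prime to $q$.
\end{proof}

\begin{lemma}\label{geometric-side}
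There is a virtual constructible sheaf $\cK$ on the $R$-scheme $C$ whose trace
function is $\Theta$ for every $R\to\FF$. On the geometric generic fibre, it
is a combination of direct factors of sheaves $R^if_!\Lambda$.
\end{lemma}
\begin{proof}
Call a \emph{colour} a pair $c=(e,\mu)$ consisting of a non-zero multi-exponent $e$ for
$(u,u',t_1,\dots,t_b)$ and a dominant coweight $\mu$ of $\PGL_n$. The constant term of
$f_z$ is the unit of the Hecke algebra. Expand the other terms by Cauchy's
formula. The inverse Satake transform of the suitably normalized irreducible
characters is given by universal integral polynomials in $q_z$, see \cite[\S4]{Gro}. It follows
that the coefficient of exponent $\delta e$ in $f_z$ takes the value
$\tr(\Fr_z\mid P_c)$ on the double coset of $\mu$. Here $P_c$ is a virtual sheaf,
independent of $z$ and $\FF$, which is a combination of Tate twists of representations of
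$G^\ad$. We regard it as a $\ZZ/2\ZZ$-graded sheaf. For given $e$, only finitely many $P_c$ are non-zero.

Consider the $R$-scheme of families $(D_c)$ of pairwise disjoint reduced
divisors on $C$, indexed by the colours with $P_c\neq0$, such that
\[
\sum_{c=(e,\mu)}\deg(D_c)\,e=(1,1,d,\dots,d)
\]
and such that the point contributing $u'$ is $y$. This scheme is of finite type. The
external symmetric powers of the $P_c$, formed with the sign rule, give a graded
sheaf $P$ on it, with trace function $\prod_c\prod_{z\in D_c}\tr(\Fr_z\mid P_c)$.

Let $Z$ be the scheme of such families together with a map
$g\colon\bar C-\bigcup D_c\to\PGL_n$ which is trivial on $NS$ and has relative
position $\mu$ at each point of $D_{(e,\mu)}$. It is again of finite type. Indeed, in the adjoint
representation the entries of $g$ are sections of $\mathcal O(m\sum D_c)$ for a
fixed large $m$, so $Z$ is locally closed in a vector bundle. Map $Z$ to $C$ by the point contributing
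$u$, and let $\cK$ be the direct image of $P$ with proper supports. By
Grothendieck's trace formula, its trace function is $\Theta$.

On the finite cover of $Z$ where the points of the $D_c$ are ordered, the pull-back of
$P$ is geometrically a sum of direct factors of the cohomology of fibre products of copies of
$Y$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of theorem~\ref{geometric-lift}]
Enlarge $R$ so that the sheaves making up $\cK$ are lisse on an open subset
$U\subset C$ whose complement in $\bar C$ is finite \'etale over $R$. Fix a closed fibre. By
lemma~\ref{geometric-side} and the invariance of geometric monodromy
in~\ref{reductions}, it suffices to show that $L$ is a geometric constituent of
one of these sheaves on that fibre. Suppose that it is not.

List $L$, the geometric constituents of these sheaves, and the classes in
lemma~\ref{spectral}, without repetition. Over some finite field, all members of this finite list
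have models which are pure of weight zero. By \cite[3.3.1]{Del:weil}, the
Gram matrix of their trace functions on $U(\FF)$ is $q(1+O(q^{-1/2}))$. These functions are therefore
linearly independent for all large extensions $\FF$. Expand $\Theta$ in terms of them. By
lemma~\ref{geometric-side}, the coefficient of the trace function of $L$ is zero.

On the other hand, (\ref{eigenvalue}) does not change when $\tau$ is twisted by a
geometrically trivial character. By lemma~\ref{spectral}, the same coefficient is thus a positive
multiple of $\tr(\Fr_y\mid L^\vee)\prod c_i(L)$. The sheaf $\End(L)\otimes M_i$ is
pure of weight zero and has $\rH^2_c=\Lambda(-1)$, so
$c_i(L)=q^d(1+O(q^{-1/2}))$. An invertible matrix has infinitely many
powers with non-zero trace, so $\tr(\Fr_y\mid L^\vee)\neq0$ for
infinitely many $\FF$. This is a contradiction.
\end{proof}

\section{The obstruction in families}\label{families}
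\begin{prop}\label{constancy}
Let $H$ be the Tannaka group of a pure motivic local system on a smooth connected
curve $C$, and let $x$ and $y$ be points of the smooth completion of $C$. Up to
conjugation in $H$, the homomorphisms $s_x$ and $s_y$ induce the same map $\Pi\to\pi(H)$.
\end{prop}
\begin{proof}
We can shrink $C$ and replace it by finite covers, since $x$ and $y$ are allowed to
lie at infinity. So we can assume that $H_{\mathrm{mon}}$ is connected and is a quotient of the group
$G$ of section~\ref{lifting}, for a suitable family. By theorem~\ref{geometric-lift}, we can also assume
that a faithful representation of $\wtG$ occurs in the realization of a pure motivic
local system. Let $H'$ be the Tannaka group of its direct sum with the given one.
Then $H'_{\mathrm{mon}}\to H_{\mathrm{mon}}$ factors through $\wtG$.

By~\ref{mls}, the two maps $\Pi\to\pi_1(H')$ given by $x$ and $y$ agree in
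$\pi_1(H'/H'_{\mathrm{mon}})$. Their difference thus takes values in the image of
$\pi_1(H'_{\mathrm{mon}})$. This group maps to zero in $\pi_1(H)$, because $\wtG$ is
simply connected.
\end{proof}

\begin{cor}\label{specialization}
If $K$ is a lisse self-dual class on a smooth connected variety, then $w(K_x)$ is
independent of $x$. If $Y$ is proper over a smooth connected curve $C$ and $K$ is any
self-dual class on $Y$, then $w(Y_s,\psi_sK)$ is independent of $s\in C$.
\end{cor}
\begin{proof}
Joining points by curves in the first case, and taking the direct image in the
second, it suffices to show that $w(\psi_sK)$ is constant for a self-dual class on
$C$. On a dense open subset, $K$ is a combination of classes $\cV+\cV^\vee$ and of
simple motivic local systems $\cV$ with $\cV^\vee\cong\cV(j)$. The former
contribute zero, and so do the latter when their pairing is alternating. When it is symmetric,
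the Tannaka group of $\cV$ lies in a group of orthogonal similitudes and the proposition applies.
\end{proof}

\begin{cor}\label{abelian}
Let $A$ be an abelian variety over $\bar\QQ$ with Mumford--Tate group $G_A$. Then
the map $\Pi\to\pi(G_A)$ is zero. Consequently $w(U,\tau)=0$ for every local
system $\tau$ with finite monodromy on a smooth curve $U$.
\end{cor}
\begin{proof}
By \cite[0.6.2]{And}, the image of $\cG$ acting on $\rH^1$ of an abelian variety is its
Mumford--Tate group. The variety $A$ is a fibre of the universal abelian
scheme over a connected Shimura variety for $G_A$ with neat level. This scheme is defined over $\bar\QQ$
and has a fibre of CM-type. Restrict it to a curve through both points. The
Tannaka group of its $\rH^1$ is generated by the monodromy and by the image of $\cG$
at the point $A$, so it is $G_A$. At the CM point, $\cG\to G_A$ factors through
a torus $T$, and $\pi(T)=0$. Proposition~\ref{constancy} gives the first assertion.

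It follows that $w$ vanishes on all representations of $\cD$ which factor through
$G_A^\der$. The weight graded pieces of $R\Gamma_c(U,\tau)$ are Tate motives and
direct factors of $\rH^1$ of a Jacobian, whence the second assertion.
\end{proof}

\section{Tensor products and finite monodromy}\label{twists}
\begin{thm}\label{product}
Let $E$ and $E'$ be lisse self-dual classes, of ranks $r$ and $r'$, on a dense open
subset $U$ of $\PP^1$. Then
\[
w(U,E\otimes E')=r'\,w(U,E)+r\,w(U,E').
\]
\end{thm}
\begin{proof}
Write $U=\PP^1-S$ and choose the coordinate so that $0,\infty\in U$. By
corollary~\ref{specialization}, the elements $a=w(E_x)$ and $a'=w(E'_x)$ do not depend on $x$.
By (\ref{leibniz}), $w(E_x\otimes E'_{x'})$ equals $c=r'a+ra'$ for all $x,x'\in U$.

The equation $x'=tx$ defines a smooth surface in $\PP^1\times\PP^1\times\bA^1$. Let $Y$ be
its blow-up at the points $(s,s,1)$ for $s\in S$, and let $D$ be the union of the strict
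transforms of the sections $x=s$ and $x'=s$. The pair $(Y,D)$ is semi-stable at
$t=0$ and at $t=1$. Let $K$ be the pull-back to $Y$ of $E\boxtimes E'$, extended by
zero. We compute both sides of the equality
$w(Y_0,\psi_0K)=w(Y_1,\psi_1K)$ by lemma~\ref{nearby}.

The fibre $Y_0$ is the union of the lines $x'=0$ and $x=\infty$. The first meets
$Y_0^\circ$ in $U-\{\infty\}$, where $\psi_0K=E\otimes E'_0$. As $R\Gamma_c(U,E)$ is self-dual of
dimension $r(2-|S|)$, formula (\ref{leibniz}) shows that this line contributes
$r'w(U,E)+|S|ra'+c$. Adding the contribution of the other line, we get
\[
w(Y_0,\psi_0K)=r'\,w(U,E)+r\,w(U,E')+|S|c.
\]

The curve $Y_1^\circ$ consists of a copy of $U$, on which $\psi_1K=E\otimes E'$,
and of one exceptional line $B$ with three points removed for each $s\in S$. It remains to show
that $w(B,\psi_1K)=c$. The monodromy on $B$ factors through the product of the two local
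fundamental groups at $s$, so it is abelian and its eigenvalues are roots of unity.
By~\ref{mls}, each simple constituent on $B$ is therefore of the form $\kappa\otimes M$,
with $\kappa$ of rank one and finite order and $M$ a constant motive. The complex $R\Gamma_c(B,\kappa)$ has Euler
characteristic $-1$, and $\cD$ acts trivially on its cohomology, which is
one-dimensional if $\kappa\neq1$ and made of Tate motives otherwise. So $w(B,\psi_1K)$
is the invariant $w$ of a stalk of $\psi_1K$ on $B$. Such a stalk is the nearby fibre of $K$ on a
curve transversal to $B$, and its invariant is $c$ by corollary~\ref{specialization}.
\end{proof}

\begin{thm}\label{twist}
Let $K$ be a self-dual class on a variety $X$ and let $\tau$ be a self-dual local
system of constant rank with finite monodromy. Then
\[
w(X,K\otimes\tau)=\rk(\tau)\,w(X,K).
\]
\end{thm}
\begin{proof}
Assume first that $\tau=f^*E$, where $f$ maps $X$ to an open subset $U$ of $\PP^1$ and
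$E$ is self-dual with finite monodromy. Then $w(X,K\otimes\tau)=w(U,f_!K\otimes E)$. Over
a dense open subset where $f_!K$ is lisse, the formula follows from theorem~\ref{product} and
corollary~\ref{abelian}. Over the remaining points it is obvious.

Call a self-dual virtual representation $\theta$ of a finite group $\Gamma$
\emph{neutral} if the formula holds for all $X$, all $K$ and all virtual local systems obtained
from $\theta$ and a $\Gamma$-torsor on $X$. By noetherian induction, it suffices to check this on
some dense open subset of each $X$. The neutral representations form a group. It
contains $\phi+\phi^\vee$ for every $\phi$, by lemma~\ref{duality}. By the projection formula,
a representation induced from a neutral one of even dimension is neutral.

A quadratic character is neutral, because its local system is generically the pull-back
of a Kummer sheaf on $\mathbf G_m$. Next, let $\theta$ be irreducible and self-dual of
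dimension $2$. We can assume that $\Gamma$ is a subgroup of $\SL_2(\bar\QQ)$ or
$\mathrm O_2(\bar\QQ)$ containing $-1$. Let $\widetilde U\subset\PP^1$ be the open
subset where $\Gamma/\{\pm1\}$ acts freely and let $U$ be its quotient, an affine open subset of
$\PP^1$. The twist of $\PP^1$ by a $\Gamma$-torsor on $X$ is the projectivization of a
vector bundle, so it has a rational section lying in the twist of $\widetilde U$.
After shrinking $X$, the induced $\Gamma/\{\pm1\}$-torsor is thus the pull-back of
$\widetilde U\to U$ by a map $f\colon X\to U$. The group $\pi_1(U)$ is free, so its map to
$\Gamma/\{\pm1\}$ lifts to $\Gamma$ and defines a self-dual local system $E$ of rank $2$.
Then $\tau=\eta\otimes f^*E$ with $\eta^2=1$. The first paragraph, applied to
$K\otimes\eta$, shows that $\theta$ is neutral.

Now let $\Gamma$ be supersolvable and let $\theta$ be irreducible and self-dual of
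dimension greater than one. By Borel and Serre \cite{BS}, the image of $\Gamma$
normalizes a maximal torus of the compact orthogonal or symplectic group. Hence
$\theta$ is induced from a self-dual representation of dimension $2$, on the sum of two
opposite weight spaces, and so it is neutral. All self-dual virtual representations of a
supersolvable group are therefore neutral.

For arbitrary $\Gamma$, the induction theorem over the real numbers
\cite[\S12.6]{Serre:rep} gives $1=\sum\Ind_{\Delta_i}^\Gamma\phi_i$, with supersolvable
subgroups $\Delta_i$ and real virtual representations $\phi_i$. For self-dual $\theta$,
\[
\theta-\dim\theta=\sum\Ind_{\Delta_i}^\Gamma\bigl(\phi_i\otimes(\theta-\dim\theta)\bigr)
\]
is then a sum of representations induced from neutral ones of dimension zero.
\end{proof}

\section{The multiplicativity formula}\label{multiplicativity}
\begin{thm}\label{main}
Let $h\colon Y\to X$ be a morphism of varieties, let $K$ be a self-dual class on $X$ and
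let $\tau$ be a self-dual local system of constant rank with finite monodromy on $Y$. Then
\[
w(Y,h^*K\otimes\tau)=\rk(\tau)\cdot w(X,\chi_h\cdot K).
\]
\end{thm}

By theorem~\ref{twist} we can take $\tau=\Lambda$. The assertion is then that
\begin{equation}\label{vanishing}
w(X,K\otimes N)=0\quad\text{for all $N\in\Kvar(X)$ of rank zero.}
\end{equation}
We argue by induction on $m=\dim X$, and assume (\ref{vanishing}) for all varieties of
smaller dimension. We will deform the generic fibre of $h$ in pencils. The following lemma shows
that nothing escapes to infinity in $X$ during such a deformation.

\begin{lemma}\label{boundary}
Let $X$ be smooth and connected of dimension $m$, let $K$ be a lisse self-dual class on $X$
and let $N\in\Kvar(X\times\PP^1)$ be of rank zero. Then $w(X,K\otimes\psi_sN)$ does not
depend on $s\in\PP^1$.
\end{lemma}
\begin{proof}
Choose a smooth compactification $\bar X$ whose boundary $\partial X$ has normal crossings,
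and extend $K\otimes N$ by zero to $\bar X\times\PP^1$. By
corollary~\ref{specialization}, $w(\bar X,\psi_s(K\otimes N))$ is independent of $s$. Over $X$
we have $\psi_s(K\otimes N)=K\otimes\psi_sN$. So we have to show that
\[
w\bigl(\partial X,\psi_s(K\otimes N)\bigr)=0.
\]

Stratify $X\times\PP^1$ so that $N$ is lisse on the strata and apply semi-stable reduction, as in
lemma~\ref{nearby}. This writes $\psi_s(K\otimes N)$ as a sum of direct images of classes
$\psi_sK\otimes N'$ on varieties $V_s^\circ$. Here $(V,D)$ is semi-stable, it maps to $\bar X$ in such a
way that $V-V_s-D$ maps to $X$, and $N'=\psi_sN$. By lemma~\ref{nearby}, the class $N'$ lies in
$\Kvar(V_s^\circ)$ and has rank zero, and $\psi_sK$ is lisse and self-dual. By noetherian
induction, it suffices to show that every irreducible subvariety of $V_s^\circ$ lying over
$\partial X$ has a dense open subset $T$ with $w(T,\psi_sK\otimes N')=0$.

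For $T$ smooth and small enough, the map $T\to\partial X$ factors through a smooth morphism
$g\colon T\to Z$ which is a topological fibration with connected fibres, with $\dim Z<m$. We can
also assume that $\partial X$ has an equation $z_1\cdots z_c=0$ on a Zariski neighbourhood of the image of
$T$, where each $z_i$ defines a component containing that image. A loop in a fibre of $g$ can be pushed
into a nearby fibre of $V$, and it then maps to a small punctured neighbourhood of a single point of
$\partial X$. The monodromy of $\psi_sK$ on the fibres of $g$ therefore factors through the local
fundamental group $\ZZ^c$. Its constituents are characters of finite order of this group. Each of them is the
restriction of a character of finite order of $\pi_1(T)$, obtained by applying $\psi_s$ to a Kummer
sheaf in the $z_i$.

Let $\cW$ be a simple constituent of $\psi_sK$ on $T$. By the above, there is a local system $\kappa$
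of rank one and finite order such that $\cW'=R^0g_*(\cW\otimes\kappa^{-1})$ is non-zero. As
$\cW$ is simple, $\cW=\kappa\otimes g^*\cW'$. The constituents whose class is not self-dual come in dual
pairs, and these contribute zero by lemma~\ref{duality}. If the class of $\cW$ is self-dual, then
$\kappa^2$ is trivial on the fibres of $g$, so it is the pull-back of a character of finite order on
$Z$. By Kummer theory, this character has a square root after shrinking $Z$. We can thus
choose $\kappa$ with $\kappa^2=1$, and then $\cW'$ is self-dual. Theorem~\ref{twist} gives
\[
w(T,\cW\otimes N')=w(T,g^*\cW'\otimes N')=w(Z,\cW'\otimes g_!N').
\]
The last term is zero by (\ref{vanishing}) for $Z$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}]
For $N\in\Kvar(X)$ put $\delta(N)=w(X,K\otimes(N-\rk N))$, and write $\delta(Y)$ for
$\delta([Y])$. We prove that $\delta(Y)=0$ by a second induction, on $d=\dim Y$. The two
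induction hypotheses allow us to remove nowhere dense closed subsets from $X$ and from $Y$. So we can assume that $X$ is
smooth and connected, that $K$ is lisse, and that $Y$ is irreducible and dominates $X$. If $d=m$, we can assume
that $h$ is finite \'etale, and theorem~\ref{twist} applies to $h_*\Lambda$.

Suppose that $d>m$. Let $k$ be the function field of $X$ and put $n=d-m+1$. By what precedes,
$\delta$ is a birational invariant of $k$-varieties of dimension $n-1$, additive on components. It
vanishes on ruled ones, because $[Z\times\PP^1]=2[Z]$.

Let $W$ be a smooth projective $k$-variety of dimension $n$. Let $E$, $A$ and $B$ be smooth divisors on
$W$, with $E$ possibly empty, such that $E+A+B$ has normal crossings and $B$ is linearly equivalent to $E+A$.
We claim that
\begin{equation}\label{double-point}
\delta(B)=\delta(E)+\delta(A).
\end{equation}
Blow up $E\cap B$ and then the intersection of the strict transforms of $A$ and $B$. The result is
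a smooth variety $W'$ on which the pencil spanned by $E+A$ and $B$ defines a morphism to $\PP^1_k$. The
fibres at $0$ and $\infty$ are reduced with normal crossings, and they are birational to $E\cup A$
and to $B$. After shrinking $X$, this spreads out to a projective morphism $W'\to X\times\PP^1$ such that
$W'$ is semi-stable at $0$ and $\infty$. Apply lemma~\ref{boundary} to $N=[W']-\rk[W']$. The function
$\rk[W']$ is a combination of classes of varieties of dimension at most $m+1$. By
lemma~\ref{nearby}, for $s=0,\infty$ the class $\psi_sN$ has rank zero and differs from $[W'_s]$ by classes of
varieties of dimension less than $d$. Hence $w(X,K\otimes\psi_sN)=\delta(W'_s)$, which proves
(\ref{double-point}).

By Bertini's theorem and (\ref{double-point}) with $E$ empty, $\delta$ takes the same value on all smooth members of a very ample linear
system. By (\ref{double-point}) again, this value is additive in the system, so it extends to a
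homomorphism on $\mathrm{Pic}(W)$. Given any smooth divisor $E$, choose $A$ general such that $A$
and $E+A$ are very ample. A last application of (\ref{double-point}) shows that this homomorphism
takes the class of $E$ to $\delta(E)$.

The generic fibre of $h$ is birational to a hypersurface in $\PP^n_k$, say of degree $e$. Let
$W\to\PP^n_k$ be an embedded resolution of it, by blow-ups with smooth centres. If $Y'$ is the strict
transform, the $E_i$ are the exceptional divisors and $P$ is the pull-back of a general hyperplane, then
$Y'+\sum a_iE_i$ is linearly equivalent to $eP$ for suitable integers $a_i$. These divisors are all smooth, and $P$ and the $E_i$
are ruled. Therefore $\delta(Y)=\delta(Y')=0$.
\end{proof}

\section{The conjecture of Fontaine and Mazur for spin lifts}\label{galois}
\subsection{Weak geometric lifts.}
Let $M$ be a pure motive over $\bar\QQ$ and let $G\subset\GL(M)$ be a connected reductive group
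containing the image of $\cG^0$. The motive has a model over a number field, so its $p$-adic
realization gives a homomorphism $\rho_M$ from an open subgroup of $\Gal(\bar\QQ/\QQ)$ to
$G(\bar\QQ_p)$. Let $F$ be a number field and let $\wtG$ now be any connected reductive group with
$\wtG^\ad=G^\ad$. A geometric representation
$\tilde\rho\colon\Gal(\bar\QQ/F)\to\wtG(\bar\QQ_p)$ is a \emph{weak geometric lift} for $(M,G)$
if the projections of $\tilde\rho$ and $\rho_M$ to $G^\ad$ agree on an open subgroup. We say that it
\emph{comes from algebraic geometry} if all irreducible subquotients of $r\circ\tilde\rho$ do, for
every representation $r$ of $\wtG$.

If $M$ has a perfect symmetric pairing with values in a Tate motive, we call it \emph{orthogonal}. Its
\emph{spin lifts} are the weak geometric lifts for $(M,\GO(M)^0)$.

\begin{prop}\label{criterion}
If the map $\Pi\to\pi(G)$ is zero, then every weak geometric lift for $(M,G)$ comes from algebraic geometry.
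This applies to the spin lifts of an orthogonal motive $M$ with $w(M)=0$.
\end{prop}
\begin{proof}
There is a sum $M'$ of pure motives, containing $M$, whose Tannaka group $H$ is such that
$H^{0,\der}\to G^\der$ lifts to the universal cover. Let $r$ be an irreducible representation of $\wtG$ on a
space $V$. It defines a homomorphism $H^0\to G^\ad\to\PGL(V)$. The pull-back $H'$ of $\GL(V)$ is a
central extension of $H^0$ by $\mathbf G_m$ which splits over $H^{0,\der}$. So $\mathbf G_m$ embeds in the torus
$H'/H'^{\,\der}$. It is a direct factor of this torus, and hence the extension splits. We obtain
a lift $H^0\to\GL(V)$, which is a direct factor of the restriction of a representation of $H$.

Over a finite extension $F'$ of $F$, the Galois group acts on $M'$ through $H^0$. The resulting representation $\rho'$ on
$V$ is, for $F'$ large enough, a direct factor of a sum of twisted cohomology groups of smooth projective
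$F'$-varieties. It has the same projectivization as $r\circ\tilde\rho$, so
$r\circ\tilde\rho=\rho'\otimes\kappa$ on $\Gal(\bar\QQ/F')$ for some character $\kappa$. This character occurs in
$(r\circ\tilde\rho)\otimes\rho'^{\,\vee}$, so it is geometric, and it comes from algebraic geometry by
\cite[\S6]{FM}. By the K\"unneth formula, the irreducible subquotients of $r\circ\tilde\rho$ come from
algebraic geometry over $F'$. Regarding an $F'$-variety as an $F$-scheme induces its cohomology from $F'$ to
$F$, and this gives the same statement over $F$.
\end{proof}

The splitting argument also applies to $\wtG\to G^\ad$ if the centre of $\wtG$ is a torus. For such $\wtG$, and under the
hypothesis of the proposition, weak geometric lifts thus exist over a finite extension.

\begin{thm}\label{FM-main}
Let $X$ be a smooth connected projective variety of dimension $d$ and let $\cV$ be a pure motivic
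local system on $X$ which is isomorphic to a Tate twist of its dual. Let $h\colon Y\to X$ be smooth and projective of
relative dimension $n$, let $\Gamma$ be a finite group of $X$-automorphisms of $Y$ and let $\theta$ be a self-dual
representation of $\Gamma$. Put
\[
\cH=\Hom_\Gamma(\theta,R^nh_*\Lambda)\qquad\text{and}\qquad M=\rH^d(X,\cV\otimes\cH).
\]
Then $w(M)=\rk(\cH)\,w(\rH^d(X,\cV))$. If $M$ is orthogonal, and if $\rk(\cH)$ is even or $\cV=\Lambda$, then
every spin lift of $M$ comes from algebraic geometry.
\end{thm}
\begin{proof}
Put $\cH^i=\Hom_\Gamma(\theta,R^ih_*\Lambda)$. The class $\sum(-1)^i\cH^i$ is the direct image of a sheaf on
$Y/\Gamma$ which, on the strata of a suitable stratification, is a self-dual local system with finite monodromy.
Theorem~\ref{main}, applied to each stratum, gives
\[
\sum_iw(X,\cV\otimes\cH^i)=\Bigl(\sum_i\rk\cH^i\Bigr)w(X,\cV).
\]
The classes of $\cH^i$ and $\cH^{2n-i}$ are dual, so on both sides only the term $i=n$ survives. In the same way, Poincar\'e
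duality on $X$ leaves only the cohomology in degree $d$. This proves the formula.

Theorem~\ref{main}, applied to the map from $X$ to a point, gives $w(X,\Lambda)=0$. So $w(M)=0$ in both cases, and
proposition~\ref{criterion} applies.
\end{proof}

\begin{cor}
Let $\cV$ and $\cV'$ be pure motivic local systems of even rank on an affine open subset $U$ of $\PP^1$, each
isomorphic to a Tate twist of its dual. Assume that $\cV\otimes\cV'$ has no invariants under any of the local
monodromies and that $M=\rH^1_c(U,\cV\otimes\cV')$ is orthogonal. Then every spin lift of $M$ comes from algebraic geometry.
\end{cor}
\begin{proof}
The hypothesis on the local monodromies implies that $M$ is pure and that the other cohomology groups vanish. Theorem~\ref{product} gives $w(M)=0$.
\end{proof}

\begin{cor}
Let $A$ be an abelian variety over a number field. Every weak geometric lift for $(\rH^1(A),G_A)$ comes from
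algebraic geometry. In particular, the conjecture of Fontaine and Mazur holds for the representations of lifted
abelian $D_k^{\mathbf H}$-type of \cite[\S5]{Noot}.
\end{cor}
\begin{proof}
Combine corollary~\ref{abelian} with proposition~\ref{criterion}.
\end{proof}

\subsection{Examples.}
\subsubsection{}
Take $n=1$ and $\Gamma=1$ in theorem~\ref{FM-main}. The rank of $\cH$ is then always even. So the theorem applies to
$\rH^d(X,\cV\otimes R^1h_*\Lambda)$ for every smooth projective family of curves and every $\cV$, as soon as this motive is orthogonal.
\subsubsection{}
Take $n=0$ and let $X$ be a compact connected Shimura variety of Hodge type. The theorem applies to the middle cohomology with
coefficients in any algebraic representation which is self-dual up to a Tate twist, tensored with any self-dual representation of even
dimension of a finite quotient of the level subgroup.
\subsubsection{}
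Take $X$ to be a point and $\cV=\Lambda$. The theorem then covers $\Hom_\Gamma(\theta,\rH^n(Y))$ for every smooth projective $Y$ of
dimension $n$, with $\theta$ orthogonal if $n$ is even and symplectic if $n$ is odd. For $n=2$ and $\Gamma=1$, this extends the
Kuga--Satake construction to surfaces of any geometric genus.

\end{document}
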